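\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Hy}{\mathbb{H}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\UU}{\mathcal{U}}
\newcommand{\e}{\varepsilon}
\newcommand{\ka}{\kappa}
\newcommand{\la}{\lambda}
\newcommand{\p}{\partial}
\newcommand{\I}{\infty}
\newcommand{\lec}{\lesssim}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\sech}{sech}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}

\title[Global dynamics at arbitrary energy]{Global dynamics at arbitrary energy for focusing Klein-Gordon equations on hyperbolic space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider radial finite energy solutions of the undamped equation $\ddot u-(\Delta+1)u+\mu^2u=u^p$ on $\Hy^3$, with a small mass $\mu>0$. For $p=2$ we classify all of them, with no restriction on the energy. In each time direction a solution blows up, scatters to zero, or scatters to the ground state. The data of the last kind form a connected analytic hypersurface which separates the other two kinds. Thus the nine-set picture, found by Nakanishi and Schlag slightly above the ground state energy in $\R^3$, here describes the whole phase space. For $p=3$ we prove soliton resolution, excited states included, up to an energy which tends to infinity as $\mu\to0$. No genericity or spectral hypothesis is made. The main step is a rigidity theorem: a solution which neither receives nor emits radiation is stationary. The Euclidean problem is not settled here.
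\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper concerns the long-time behavior of large radial solutions of the focusing Klein-Gordon equation on three-dimensional hyperbolic space,
\begin{equation}\label{KG}
\ddot u-(\Delta+1)u+\mu^2u=u^p,\qquad u:\R\times\Hy^3\to\R,\quad p\in\{2,3\},\quad \mu>0.
\end{equation}
The spectrum of $-(\Delta+1)$ is $[0,\I)$, so $\mu$ is the mass gap. The phase space is $\HH:=H^1_{\rm rad}\times L^2_{\rm rad}$, and the conserved energy of $\vec u=(u,\dot u)$ is
\[
E(\vec u):=\frac1{4\pi}\int_{\Hy^3}\Big[\frac{\dot u^2+|\nabla u|^2+(\mu^2-1)u^2}2-\frac{u^{p+1}}{p+1}\Big].
\]
A \emph{stationary state} is a time-independent solution in $\HH$, zero included. A solution \emph{scatters to} a stationary state if their difference is a free wave plus $o(1)$ in $\HH$. It \emph{blows up} if its time of existence is finite. Unless stated otherwise, both terms refer to positive times.

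For the cubic equation in $\R^3$, the solutions below the energy of the ground state $Q$ blow up or scatter to zero, by Payne, Sattinger \cite{PS} and Ibrahim, Masmoudi, Nakanishi \cite{IMN}. Nakanishi and Schlag \cite{NS,NS2} treated the energies less than $E(Q)+\e^2$. There scattering to $\pm Q$ is a third possibility, and it occurs on a hypersurface separating the other two. Combining both time directions gives nine sets. G\'omez and Krieger \cite{GK} have made part of this theory effective. Two questions are left open by these works. Does every global radial solution, however large, scatter to a stationary state? This is the soliton resolution conjecture. And is the threshold of blow-up for large data still governed by the ground state, as in the numerical study of critical phenomena \cite{BCT}?

Soliton resolution is known for several radial equations \emph{without mass}, through the channels of energy of Duyckaerts, Kenig, Merle \cite{DKM}; see also \cite{KLS,JLX,DY}. A mass destroys these channels, because oscillations of frequency below $\mu$ do not propagate. One then has to exclude breathers and more general recurrent motions. This is delicate even for small periodic solutions on the line \cite{SK,GGSZ}. With a mass, convergence to solitary waves has been proved in the presence of damping, by Burq, Raugel, Schlag \cite{BRS} and C\^ote, Martel, Yuan \cite{CMY}, and locally in space for point nonlinearities, by Komech and Komech \cite{KK}. General decomposition theorems such as \cite{T,MSW} split off a free wave but do not identify what remains. On hyperbolic space, see Anker, Pierfelice \cite{AP} for small data, and Banica, Duyckaerts \cite{BD} for the Schr\"odinger equation below the ground state. We know of no published classification at all energies for an undamped focusing Klein-Gordon equation with a pure power.

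Our first theorem is such a classification. For $p=2$ there is exactly one nonzero stationary state, which we denote by $Q$.

\begin{thm}\label{thm:quad}
Let $p=2$. There is $\mu_0>0$ such that the following holds for $0<\mu\le\mu_0$. Every solution with data in $\HH$, of any energy, does exactly one of the following:
\begin{enumerate}
\item it blows up,
\item it scatters to $0$,
\item it scatters to $Q$.
\end{enumerate}
The same is true for negative times, and all nine combinations occur. The data in case (3) form a closed, connected, real analytic hypersurface of $\HH$. Near each of its points, case (1) holds on one side and case (2) on the other.
\end{thm}

In particular, along every continuous path of data from scattering to blow-up, every threshold solution scatters to $Q$.

The cubic equation has excited states. By the symmetric mountain pass theorem, whose levels increase with $\mu$, the number of stationary states below the energy $E_0$ tends to infinity with $E_0$, uniformly in $\mu\le1$.

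\begin{thm}\label{thm:cubic}
Let $p=3$. For every $E_0>0$ there is $\mu_0>0$ such that the following holds for $0<\mu\le\mu_0$. There are finitely many stationary states of energy less than $E_0$. Every solution in $\HH$ with $E(\vec u)<E_0$ either blows up or scatters to one of them.
\end{thm}

Put $\UU:=\HH$ if $p=2$, and $\UU:=\{E<E_0\}$ if $p=3$. Let $\B\subset\UU$ be the set of data which blow up, and $\M_\phi\subset\UU$ the set of those which scatter to $\phi$. We write $J(\phi):=E(\phi,0)$, and $d(\phi)$ for the radial Morse index of $\phi$. It is positive for $\phi\ne0$.

\begin{thm}\label{thm:mfd}
Under the hypotheses of Theorem \ref{thm:quad} or \ref{thm:cubic}, each $\M_\phi$ is an embedded real analytic submanifold of codimension $d(\phi)$. Every point of $\UU$ in $\overline{\M_\phi}\setminus\M_\phi$ belongs to some $\M_\psi$ with $J(\psi)>J(\phi)$. The sets $\B$ and $\M_0$ are open, and their union is dense in $\UU$.
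\end{thm}

These results fall short of the Euclidean conjecture. If the mass is rescaled to one, then \eqref{KG} is posed on the space of curvature $-\mu^{-2}$, and the equation of \cite{NS} is the limit $\mu\to\I$. Our proof needs $\mu$ small and gives no numerical value for $\mu_0$. On the other hand, the theorems do not follow from the massless case by continuity, since the mass changes the dynamics at times and distances beyond $1/\mu$. Moreover, $\mu_0$ is independent of the energy in Theorem \ref{thm:quad}.

The reduction to solutions without radiation follows \cite{KK,T}. Comparing such a solution with a stationary one, starting from spatial infinity, is the idea of \cite{DKM}. In place of the channels of energy we use the exact nonreflecting boundary condition known from numerical analysis \cite{EM,H}. Global center-stable manifolds for a massless defocusing equation with a potential were obtained by Jia, Liu, Schlag, Xu \cite{JLSX}.

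Section \ref{s:stat} treats the stationary equation and proves a spectral gap property for the states that occur. Section \ref{s:mfd} contains the local theory near such a state. The rigidity theorem is proved in Section \ref{s:rig}. Section \ref{s:blow} shows that global solutions are bounded, and Section \ref{s:scat} that they scatter. The theorems are concluded in Section \ref{s:class}. A table of notation is appended.

\section{The stationary states}\label{s:stat}

Let $r$ be the distance to the origin. From now on we work with $v:=u\sinh r$, for which \eqref{KG} reads
\begin{equation}\label{eq}
\ddot v-v_{rr}+\mu^2v=F(v):=v^p\sinh^{1-p}r,\qquad v(t,0)=0.
\end{equation}
Then $\HH=H^1_0(0,\I)\times L^2(0,\I)$, and
\[
\|\vec v\|^2:=\int_0^\I[\dot v^2+v_r^2+\mu^2v^2]\,dr,\qquad E=\frac12\|\vec v\|^2-\frac1{p+1}\int_0^\I vF(v)\,dr.
\]
We denote by $F'(v)$ the derivative in $v$, and by $S(t)$ the free propagator. The constants in this section are independent of $\mu$.

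From $|v|\le\sqrt r\,\|v_r\|_2$ and Hardy's inequality we get
\begin{equation}\label{Fbd}
|F(v)|\le r^{p/2}\sinh^{1-p}r\,\|v_r\|_2^p,\qquad \|F(v)\|_{L^1\cap L^2}\lec\|v_r\|_2^p.
\end{equation}
Hence \eqref{eq} has an analytic local flow on $\HH$, and a solution continues as long as it is bounded. Moreover $|\p_t\log(1+\|\vec v\|^2)|\lec1+\|\vec v\|^2$, because $p\le3$. So on any interval $I$ of length one,
\begin{equation}\label{avg}
\int_I\|\vec v\|^2dt\le A\implies\sup_I\|\vec v\|\le C(A).
\end{equation}
The function $y(t):=\|v(t)\|_2^2$ satisfies
\begin{equation}\label{vir}
\ddot y=(p+3)\|\dot v\|_2^2+(p-1)(\|v_r\|_2^2+\mu^2y)-2(p+1)E.
\end{equation}

Consider a sequence of solutions which are uniformly bounded in $\HH$ on intervals exhausting $\R$. A subsequence converges locally uniformly in $(t,r)$, and weakly in $\HH$ at each time. By \eqref{Fbd} and dominated convergence the limit is a solution, and its energy is at most the lower limit of the energies along that subsequence. This is what we mean by a \emph{limit} of such a sequence.

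Let $X$ be the Banach space of those $\phi$ for which $\phi(r)/(e^{r/8}-1)$ is bounded and continuous on $[0,\I)$, with the supremum of the modulus of this quotient as norm. On bounded subsets of $X$ we have $|F'(\phi)|\lec e^{-7r/8}$ and $|F(\phi)|\lec e^{-3r/4}$. The Dirichlet Green function of $-\p_r^2+\ka^2$ is
\begin{equation}\label{G}
G_\ka(r,s)=\int_0^{\min(r,s)}e^{-\ka(r+s-2x)}dx,\qquad(\p_r+\ka)G_\ka=e^{-\ka(s-r)}1_{s>r}.
\end{equation}
For $|\ka|\le1/16$, the operator $G_\ka$ is compact from the space of functions $O(e^{-r/2})$ into $X$, and it is analytic in $\ka$. Define
\begin{equation}\label{Phi}
\Phi(\phi,\mu):=\phi-G_\mu F(\phi).
\end{equation}
For $0<\mu\le1/16$ the zeros of $\Phi(\cdot,\mu)$ in $X$ are exactly the stationary states. For $\mu=0$ as well, every zero satisfies
\begin{equation}\label{statbd}
\|\phi\|_X\lec\|\phi'\|_2^p,\qquad\int[\phi'^2+\mu^2\phi^2]\,dr=\int\phi F(\phi)\,dr=\frac{2(p+1)}{p-1}J(\phi).
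\end{equation}

We do not need to know whether the zeros at $\mu=0$ are nondegenerate, because the mass unfolds any degeneracy. What matters in the next lemma is that $\theta<1$.

\begin{lem}\label{lem:dist}
For every $K>0$ there are $\theta\in[0,1)$, $C$ and $n$ with the following property. For all small $\mu>0$ there is a set $P_\mu\subset X$ of at most $n$ points such that
\[
\dist_X(\phi,P_\mu)\le C\mu^{-\theta}\|\Phi(\phi,\mu)\|_X\qquad(\|\phi\|_X\le K).
\]
\end{lem}

\begin{proof}
Let $\Phi(\phi_0,0)=0$ and $V:=F'(\phi_0)$. We first show that the differential of $\Phi$ in $(\phi,\mu)$ is onto at $(\phi_0,0)$. The operator $\p_\phi\Phi=1-G_0V$ is Fredholm of index zero. Its kernel consists of solutions of $\psi''=-V\psi$, $\psi(0)=0$, and so has dimension at most one.

Suppose that it contains $\psi\ne0$. Then $\phi_0\ne0$, and the functional $h\mapsto\int V\psi h\,dr$ annihilates the range. Since $\p_\ka G_\ka|_{\ka=0}=-rs$, we have
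\[
\p_\mu\Phi=r\int_0^\I sF(\phi_0)\,ds=r\phi_0(\I),\qquad\int_0^\I V\psi\,\p_\mu\Phi\,dr=\psi(\I)\phi_0(\I).
\]
Both $\psi$ and $\phi_0$ are nonzero bounded solutions of a Volterra equation
\[
h(r)=h(\I)-\int_r^\I(s-r)q(s)h(s)\,ds
\]
with $q$ exponentially decaying. Hence their limits are nonzero, and the differential is onto.

By the analytic inverse function theorem, the zeros of $\Phi$ near $(\phi_0,0)$ form an analytic curve $(\phi(a),m(a))$, with $\phi(0)=\phi_0$ and $m(0)=0$. Moreover, for every $(\phi,\mu)$ near $(\phi_0,0)$ there is a small $a$ such that
\begin{equation}\label{IFT}
\|\phi-\phi(a)\|_X+|\mu-m(a)|\lec\|\Phi(\phi,\mu)\|_X.
\end{equation}

Next we show that $m\not\equiv0$. The zeros of $\Phi(\cdot,0)$ at which $m\not\equiv0$ are isolated. The others therefore form a closed set, which is a one-dimensional manifold without boundary. It consists of critical points of $J$, so $J$ is constant on each component. By \eqref{statbd} and the compactness of $G_0$, a component is compact, hence a circle. But $\phi\mapsto\phi'(0)$ is continuous and injective on it, by uniqueness for the ODE. This is impossible.

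After a change of parameter we thus have $m(a)=\pm a^k$ with $k\ge1$. For $\mu>0$,
\[
|\mu-m(a)|\ge\big|\mu-|a|^k\big|\ge\mu^{1-1/k}\big|\mu^{1/k}-|a|\big|.
\]
With \eqref{IFT}, this proves the desired inequality near $\phi_0$, for $\theta=1-1/k$ and the two points $\phi(\pm\mu^{1/k})$.

By compactness there are finitely many zeros $\phi_0$ in the ball $\|\phi\|_X\le K$, and $0$ is among them. Let $P_\mu$ consist of the corresponding pairs of points, and take the largest $\theta$. On the rest of the ball, outside the chosen neighborhoods, compactness gives $\|\Phi(\phi,\mu)\|_X\gtrsim1$ for small $\mu$. There the inequality is trivial.
\end{proof}

For a stationary state $\phi$ let
\[
V:=F'(\phi),\qquad L:=-\p_r^2+\mu^2-V.
\]
The number of negative eigenvalues of $L$ is $d(\phi)$. It is positive if $\phi\ne0$, since $\langle L\phi,\phi\rangle=-(p-1)\int\phi F(\phi)\,dr$. We say that $\phi$ has the \emph{gap property} if
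\begin{equation}\label{gap}
1-G_\ka V\text{ is injective on }X\text{ for }0\le\ka\le\mu.
\end{equation}
This means that $L$ has no eigenvalue in $[0,\mu^2)$ and no resonance at $\mu^2$.

\begin{lem}\label{lem:gap}
Given $K$, let $\mu>0$ be small enough. Then there are finitely many stationary states with $\|\phi\|_X\le K$, and all of them have the gap property.
\end{lem}

\begin{proof}
Use Lemma \ref{lem:dist} with $K+1$. These states belong to $P_\mu$. Applying the lemma to $\phi+\tau\psi$ and letting $\tau\to0$ gives $\|\psi\|_X\le C\mu^{-\theta}\|(1-G_\mu V)\psi\|_X$. Since $\|(G_\ka-G_\mu)V\|_{X\to X}\lec\mu$ for $0\le\ka\le\mu$, and $\theta<1$, we obtain \eqref{gap}.
\end{proof}

Finally let $p=2$. A nonzero stationary state is then positive, as $\phi=G_\mu F(\phi)$. We use the following theorem of Mancini and Sandeep \cite{MS}: if $N\ge3$, $1<p<(N+2)/(N-2)$ and $\la<(N-1)^2/4$, then $-\Delta u-\la u=u^p$ has a positive solution in $H^1(\Hy^N)$, unique up to isometries. So there is one nonzero stationary state $Q$.

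The weakly continuous functional $\int vF(v)\,dr$ attains its maximum on the unit ball of $H^1_0$, and a multiple of the maximizer must be $Q$. Writing $\vec Q=(Q,0)$, we conclude that
\begin{equation}\label{sharp}
d(Q)=1,\qquad\int vF(v)\,dr\le\|(v,0)\|^3/\|\vec Q\|,\qquad\|\vec Q\|^2=6J(Q).
\end{equation}

\section{Center-stable manifolds}\label{s:mfd}

In this section $\mu$ is fixed, and $\phi$ is a stationary state with the gap property. Constants may depend on both. Since the nonlinearity in \eqref{eq} is localized, smoothing estimates of Kato's type \cite{Ka} suffice. For functions on $\{t>0,\ r>0\}$ put
\begin{gather*}
\|z\|_Y:=\|r^{-1}e^{-r/4}z\|_{L^2_{t,r}},\qquad\|g\|_{Y'}:=\|r^{1/4}e^{r/4}g\|_{L^2_{t,r}},\\
\|z\|_Z:=\|z\|_Y+\sup_{t\ge0}\|\vec z(t)\|,\qquad\|q\|_*:=\sup_{t,r}r^{5/4}e^{r/2}|q|.
\end{gather*}
Elements of $Z$ are continuous in $\HH$. Note that $\|qz\|_{Y'}\le\|q\|_*\|z\|_Y$ and $\|V\|_*<\I$. Let $-k_j^2$ be the negative eigenvalues of $L$, with $k_j>0$ and orthonormal eigenfunctions $\rho_j$. Put $\ell_j(z_0,z_1):=\langle k_jz_0+z_1,\rho_j\rangle$.

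\begin{lem}\label{lem:lin}
Let $\ddot z+Lz=g$ for $t\ge0$, with $\vec z(0)\in\HH$.
\begin{enumerate}
\item If $g\in Y'$, then $z\in Z$ if and only if
\begin{equation}\label{stab}
\ell_j(\vec z(0))=-\int_0^\I e^{-k_jt}\langle g(t),\rho_j\rangle\,dt\qquad(1\le j\le d(\phi)).
\end{equation}
In that case $\|z\|_Z\lec\|\vec z(0)\|+\|g\|_{Y'}$, and $z$ is a free wave plus $o(1)$ in $\HH$.
\item There is $\e_0>0$ such that if $g=qz$ with $\|q\|_*\le\e_0$, and $\vec z$ is bounded in $\HH$, then $z\in Z$.
\end{enumerate}
\end{lem}

\begin{proof}
A free wave has the form
\begin{equation}\label{free}
h=\operatorname{Re}\int_0^\I\sin(kr)e^{i\omega t}a(k)\,dk,\quad\omega=\sqrt{k^2+\mu^2},\quad\|\vec h\|^2\simeq\int\omega^2|a|^2dk.
\end{equation}
Plancherel's theorem in $t$, with $dk=\omega\,d\omega/k$, gives
\[
\|h(\cdot,r)\|_{L^2_t}\lec r\|\vec h\|,\qquad\|\dot h(\cdot,r)\|_{L^2_t}\lec(1+r)^{1/2}\|\vec h\|.
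\]
The first bound yields $\|h\|_Y\lec\|\vec h\|$. By duality, the second yields for every interval $I$
\begin{equation}\label{dual}
\Big\|\int_IS(-t)(0,g(t))\,dt\Big\|\lec\|1_Ig\|_{Y'}.
\end{equation}

We take the Laplace transform in $t$, with variable $\la$, and set $\ka=\sqrt{\la^2+\mu^2}$. For $\operatorname{Re}\la\ge0$ we have $\operatorname{Re}\ka\ge0$ and $|G_\ka(r,s)|\le\min(r,1/|\ka|)$. Let $z_0$ solve the equation without the potential $V$, with the same data and source as $z$. By Plancherel,
\begin{equation}\label{z0}
\|e^{-\eta t}z_0\|_Y\lec\|\vec z(0)\|+\|e^{-\eta t}g\|_{Y'}\qquad\text{uniformly in }\eta\ge0.
\end{equation}

On $L^2(r^{-2}e^{-r/2}dr)$ the operator $G_\ka V$ is Hilbert-Schmidt. It is continuous for $\operatorname{Re}\la\ge0$ and tends to zero as $|\la|\to\I$. Suppose that $\psi=G_\ka V\psi\ne0$. Then $\psi\in X$ and $(L+\la^2)\psi=0$.

If $\ka\ne0$ is imaginary, then $\psi=ce^{-\ka r}+o(1)$ at infinity, while $\psi$ is a multiple of a real function. Hence $c=0$, and the Volterra equation from infinity gives $\psi=0$. The values $\ka\in[0,\mu]$ are excluded by \eqref{gap}. In the remaining cases $\psi$ is an eigenfunction with a negative eigenvalue, so $\la=k_j$ for some $j$. Thus $(1-G_\ka V)^{-1}$ is bounded on the closed right half-plane outside small discs about the $k_j$.

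For large $\operatorname{Re}\la$ we have
\begin{equation}\label{Lap}
\hat z=(1-G_\ka V)^{-1}\hat z_0=(L+\la^2)^{-1}(\la z(0)+\dot z(0)+\hat g).
\end{equation}
In case (1) the last expression is meromorphic for $\operatorname{Re}\la>0$, with at most simple poles at the $k_j$. Condition \eqref{stab} says that the residues vanish, so it is necessary. If it holds, then \eqref{z0}, the middle expression in \eqref{Lap}, and the maximum principle on the discs bound $\hat z$ in the Hardy space $H^2$ of the half-plane. The Paley-Wiener theorem gives the bound on $\|z\|_Y$. The energy bound and the scattering follow from \eqref{dual} applied to $Vz+g$.

In case (2), $e^{-\eta t}z\in Y$ for all $\eta>0$ by Hardy's inequality. Plancherel on $\operatorname{Re}\la=\eta$ gives, uniformly for small $\eta$,
\[
\|e^{-\eta t}z\|_Y\lec\|\vec z(0)\|+\e_0\|e^{-\eta t}z\|_Y.
\]
Absorb the last term and let $\eta\to0$.
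\end{proof}

If $v=\phi+w$ solves \eqref{eq}, then
\[
\ddot w+Lw=N(w):=F(\phi+w)-F(\phi)-Vw.
\]
We measure local closeness to $\phi$ by
\begin{equation}\label{loc}
[w]:=\sup_{t\ge0,\,r>0}r^{-1/4}e^{-r/4}|w(t,r)|\lec\sup_{t\ge0}\|\vec w(t)\|.
\end{equation}
If $\vec w$ is bounded and $w(t)\to0$ locally uniformly, then $[w(T+\cdot)]\to0$ as $T\to\I$. If $\vec w_1$ and $\vec w_2$ are bounded by $A$ in $\HH$, then
\begin{equation}\label{Lip}
N(w_1)-N(w_2)=q\,(w_1-w_2),\qquad\|q\|_*\le C(A)([w_1]+[w_2]),
\end{equation}
because $|q|\le C(A)(|w_1|+|w_2|)\,r^{(p-2)/2}\sinh^{1-p}r$.

\begin{prop}\label{prop:mfd}
Let $v_*$ be a solution which is bounded in $\HH$ for $t\ge0$ and tends to $\phi$ locally uniformly as $t\to\I$.
\begin{enumerate}
\item $v_*$ scatters to $\phi$.
\item Let $A>1+\sup_t\|\vec v_*(t)-\vec\phi\|$. There is $\e_1>0$ such that for every large $T$ there is an analytic submanifold $\mathcal W$ of codimension $d(\phi)$ through $\vec v_*(T)$ with the following properties. All data in $\mathcal W$ scatter to $\phi$. Conversely, $\mathcal W$ contains all data near $\vec v_*(T)$ whose solution satisfies $\sup_{t\ge0}\|\vec v-\vec\phi\|\le A$ and $[v-\phi]\le\e_1$.
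\item $\vec v_*(0)$ is joined to $\vec\phi$ by a path of data which scatter to $\phi$.
\end{enumerate}
If $v_*=\phi$, the tangent space of $\mathcal W$ at $\vec\phi$ is $\HH_0:=\bigcap_j\ker\ell_j$.
\end{prop}

\begin{proof}
Put $w_*:=v_*(T+\cdot)-\phi$. For large $T$, \eqref{Lip} and Lemma \ref{lem:lin}(2) give $w_*\in Z$. Then $N(w_*)\in Y'$, and Lemma \ref{lem:lin}(1) proves (1). Both $[w_*]$ and $\|w_*\|_Y$ tend to zero as $T\to\I$.

For $h\in\HH_0$ and $g\in Y'$, let $\Gamma(h,g)\in Z$ be the solution of $\ddot z+Lz=g$ with data $h+\sum_jc_j(0,\rho_j)$, where $c_j$ is the right side of \eqref{stab}. This is a bounded linear map. Choose $\e_1$ such that $2C(A)\e_1\le\min(\e_0,1/(2\|\Gamma\|))$, and consider the equation
\[
z=\Gamma\big(h,\,N(\tau w_*+z)-\tau N(w_*)\big),\qquad0\le\tau\le1.
\]
By \eqref{Lip}, for $T$ large and $h$ small the right side is a contraction of a small ball of $Z$, on which $[\tau w_*+z]\le\e_1$. It is polynomial in $(z,h,\tau)$, so the fixed point $z(h,\tau)$ is analytic. The function $\phi+\tau w_*+z(h,\tau)$ solves \eqref{eq} and scatters to $\phi$. Since $z(0,0)=z(0,1)=0$, varying $\tau$ with $h=0$ and then following the flow proves (3).

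For $\tau=1$ the data of these solutions are $\vec v_*(T)+h+\sum_jc_j(h)(0,\rho_j)$. This graph is $\mathcal W$. If $w_*=0$ then $c_j(h)=O(\|h\|^2)$, which identifies the tangent space.

Finally let $v$ be as in the converse statement. Write its data as $\vec v_*(T)+h+\sum_jc_j(0,\rho_j)$, and let $\zeta$ be the difference of $v$ and the solution constructed from the same $h$. Then $\ddot\zeta+L\zeta=q\zeta$ with $\|q\|_*\le2C(A)\e_1$. Lemma \ref{lem:lin} gives $\zeta\in Z$ and $\zeta=\Gamma(0,q\zeta)$. Hence $\zeta=0$.
\end{proof}

\section{Rigidity theorem}\label{s:rig}

We now show that a solution without radiation is stationary. The proof rests on three observations.
\begin{itemize}
\item The absence of incoming and of outgoing waves is expressed by two first order equations. In them the mass appears only through a convolution in time of norm $O(\mu)$.
\item These equations bound the solution near the origin, independently of $\mu$. For $p=2$ the bound is also independent of the energy, because $F\ge0$.
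\item At each time, the solution satisfies the stationary equation up to $\mu$ times its own oscillation. By Lemma \ref{lem:dist}, inverting that equation costs only $\mu^{-\theta}$.
\end{itemize}

\subsection{Nonradiative solutions}
Let $b(s):=\mu J_1(\mu s)/s$, where $J_1$ is the Bessel function. Then
\[
\int_0^\I e^{-\la s}b(s)\,ds=\sqrt{\la^2+\mu^2}-\la,\qquad\int_0^\I b\,ds=\mu,\qquad\int_0^\I|b|\,ds=\beta\mu,
\]
with an absolute constant $\beta\ge1$. We assume that $\beta\mu\le1/16$. For bounded functions of $t$, and $x\ge0$, define
\begin{equation}\label{BU}
B_\pm g(t):=\int_0^\I b(s)g(t\mp s)\,ds,\qquad U^\pm_xg(t):=(e^{-xB_\pm}g)(t\mp x).
\end{equation}
Thus $U_x^\pm$ is convolution with a measure on $\{\pm t\ge0\}$ of total mass $e^{-\mu x}$. This measure differs from $\delta_{\pm x}$ by at most $e^{\beta\mu x}-1$ in total variation. Under the Laplace transform, $\p_t+B_+$ and $U_x^+$ become $\ka=\sqrt{\la^2+\mu^2}$ and $e^{-\ka x}$.

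We call a solution $v$ \emph{nonradiative} if it is defined and bounded in $\HH$ for all $t\in\R$, and if for both signs
\begin{equation}\label{NR}
(\p_r\pm\p_t+B_\pm)v(\cdot,r)=\int_r^\I U^\pm_{s-r}\,F(v)(\cdot,s)\,ds
\end{equation}
in the sense of distributions on $\R\times(0,\I)$. The integral converges absolutely by \eqref{Fbd}. Stationary states are nonradiative, by \eqref{G}.

\begin{lem}\label{lem:limit}
Let $v$ be a solution which is bounded in $\HH$ for $t\ge0$. Then $S(-t)\vec v(t)$ converges weakly, as $t\to\I$, to the data of a free wave $v^+$.

Let $v_n$ be solutions which are uniformly bounded for $t\ge0$, with $\vec v_n(0)\to\vec v(0)$ in $\HH$. Then $\vec v_n^+(0)\rightharpoonup\vec v^+(0)$. If this convergence is strong and $t_n\to\I$, then every limit of $v_n(t_n+\cdot)$ is nonradiative.
\end{lem}

\begin{proof}
The free waves \eqref{free} with $a\in C_c^\I(0,\I)$ are dense. Integration by parts gives $|h|+|\dot h|\lec(1+r)^2(1+|t|)^{-2}$ for them. Since $\p_t\langle\vec v,\vec h\rangle_\HH=\int F(v)\dot h\,dr$, both statements on weak convergence follow from \eqref{Fbd} and dominated convergence. We also see that free waves tend to zero locally uniformly as $t\to\I$, and do so uniformly for data in a compact subset of $\HH$.

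Let $v^0$ be the free wave with the same data as $v$. The Laplace transform of $v-v^0$ is $G_\ka\widehat{F(v)}$. By \eqref{G}, equation \eqref{NR} with the sign $+$ holds with $1_{t>0}(v-v^0)$ on the left and $1_{t>0}F(v)$ on the right.

Now reverse time, starting from $t=T$, and let $v^T$ be the free wave with the data of $v$ at time $T$. Then \eqref{NR} with the sign $-$ holds for $t>0$, with $1_{t<T}(v-v^T)$ on the left and $1_{t<T}F(v)$ on the right. As $T\to\I$ we have $v^T\to v^+$ pointwise, and $|v^T|\lec\sqrt r$. Hence that equation holds for $t>0$ with $v-v^+$ on the left and $F(v)$ on the right.

Write these two identities for $v_n$ and translate them by $t_n$. The free waves $v_n^0$ and $v_n^+$ disappear in the limit, since their data lie in a compact set. The remaining terms converge by dominated convergence.
\end{proof}

\begin{thm}[Rigidity]\label{thm:rig}
Let $p=2$, or let $p=3$ and $E_0>0$. There is $\mu_0>0$ such that for $0<\mu\le\mu_0$ every nonradiative solution, with $E\le E_0$ in the case $p=3$, is stationary. There are finitely many such stationary states, and they have the gap property.
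\end{thm}

In the rest of this section $v$ is nonradiative, and constants are independent of $\mu$ and $v$. Put $M(r):=\sup_t|v(t,r)|$. This function is continuous and grows at most like $\sqrt r$. The right side of \eqref{NR} is continuous up to $r=0$. Hence $v\in C^1(\R\times[0,\I))$, and
\begin{equation}\label{grad}
|v_r|+|\dot v|\le\beta\mu M(r)+\int_r^\I e^{(s-r)/16}M(s)^p\sinh^{1-p}s\,ds.
\end{equation}
If $\sup_t\|\vec v\|\le A$, the right side is at most $C(A)(1+\sqrt r)$. Therefore $t\mapsto v(t)$ is continuous in $X$, and
\begin{equation}\label{HtoX}
\sup_t\|\vec v(t)\|\le A\implies\sup_t\|v(t)\|_X\le C(A).
\end{equation}

\subsection{Slow motion}
For a function of $t$ write $\osc g:=\sup g-\inf g$. The defect in the stationary equation is
\begin{equation}\label{defect}
e(t,r):=v_r+\mu v-\int_r^\I e^{-\mu(s-r)}F(v)(t,s)\,ds=(\p_r+\mu)\Phi(v(t),\mu).
\end{equation}

\begin{lem}\label{lem:slow}
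Let $R\ge0$, and suppose that for all $r\ge R$
\[
\sup_t|F'(v)|\le Ke^{-3(r-R)/4},\qquad\osc v(\cdot,r)\le\Omega e^{(r-R)/8}.
\]
Then $|\dot v|+|e|\le C(K)\mu\Omega e^{(r-R)/8}$ for $r\ge R$.
\end{lem}

\begin{proof}
The description of the kernels in \eqref{BU} gives
\[
|B_\pm g-\mu g|\le\beta\mu\osc g,\qquad|U_x^\pm g-e^{-\mu x}g|\le x\|\dot g\|_\I+\beta\mu xe^{x/16}\osc g.
\]
Let $D(r):=e^{-(r-R)/8}\sup_t|\dot v(t,r)|$, which is bounded by \eqref{grad}. For $g=F(v)(\cdot,s)$ with $s\ge R$ we have
\[
\|\dot g\|_\I\le Ke^{-5(s-R)/8}D(s),\qquad\osc g\le Ke^{-5(s-R)/8}\Omega.
\]
Subtracting \eqref{defect} from \eqref{NR}, we obtain for both signs
\[
e^{-(r-R)/8}|e\pm\dot v|\le C(K)\mu\Omega+K\int_r^\I(s-R)e^{-5(s-R)/8}D(s)\,ds.
\]
The right side therefore bounds $D(r)$. Gronwall's inequality from $r=\I$ gives $D\le C(K)\mu\Omega$, and the bound on $e$ follows.
\end{proof}

\subsection{A priori bounds}

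\begin{lem}\label{lem:bound}
In the setting of Theorem \ref{thm:rig} there is $K$ such that $\sup_t\|v(t)\|_X\le K$ for all small $\mu$. For $p=2$, both $K$ and the smallness of $\mu$ are absolute. For $p=3$ they depend only on $E_0$.
\end{lem}

\begin{proof}
\emph{Step 1: the edge of the nonlinear region.} Fix a small absolute constant $\e>0$, and let $\mu\le\e$. Put $H(r):=\sup_{s\ge r}e^{-(s-r)/8}M(s)$. The function $e^{-r}H(r)$ is continuous and tends to zero. Let $R$ be the least $r\ge1$ with $H(r)\le\e e^r$, and let $m:=H(R)$. Thus $m\le\e e^R$, with equality if $R>1$. For $r\ge R$,
\begin{equation}\label{ext}
M(r)\le me^{(r-R)/8},\qquad M(r)/\sinh r\lec\e e^{-7(r-R)/8}.
\end{equation}
Then \eqref{grad} gives
\begin{equation}\label{extgrad}
|v_r|+|\dot v|\lec\e me^{(r-R)/8}\qquad(r\ge R).
\end{equation}
Integrating from $R$ and using the definition of $m$, we find $m\le M(R)+C\e m$. Hence there is $t_0$ such that
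\begin{equation}\label{t0}
|v(t_0,R)|\ge m/2.
\end{equation}
In Steps 2 and 4 we bound $R$. There we may assume that $R>1$, so that $m=\e e^R$.

\emph{Step 2: the bound on $R$ for $p=2$.} Let $\varphi(t)$ be the multiple of $\sech(\sqrt\e(t-t_0))$ with integral one, and put $\bar v(r):=\int\varphi v\,dt$. We have $|\ddot\varphi|+\mu^2\varphi\le2\e\varphi$ and $1/\sinh r\ge2e^{-r}$. So \eqref{eq} gives
\[
\bar v''\le\int\varphi\,(2\e|v|-2e^{-r}v^2)\,dt\le\e^2e^r-e^{-r}\bar v^2.
\]
For $0\le x\le R$ let $\eta(x):=\bar v(R-x)/m$ and $\zeta(x):=\eta(x)-\e e^{-x}$. By \eqref{extgrad}, $|\bar v(R)-v(t_0,R)|\lec\sqrt\e\,m$ and $|\bar v'(R)|\lec\e m$. Together with \eqref{t0} and $\bar v(0)=0$, this yields
\[
\zeta''\le-\e e^x\eta^2,\qquad\tfrac13\le|\zeta(0)|\le2,\qquad\zeta'(0)\le C\e,\qquad|\zeta(R)|\le\e,
\]
where $C$ is independent of $\e$. In particular $\zeta$ is concave.

Suppose that $\zeta(0)<0$, and let $x_1$ be the first point where $\zeta=-1/4$. Then $\zeta'(x_1)\ge0$, and $x_1\gtrsim1/\e$ because $\zeta'\le C\e$. But $\eta\le-1/5$ on $[0,x_1]$, so $\zeta'(x_1)\le\e(C-(e^{x_1}-1)/25)<0$, a contradiction.

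Hence $\zeta(0)\ge1/3$, and concavity gives $\eta\ge1/7$ on $[0,R/2]$. Then $\zeta'\le C\e-\e(e^{R/2}-1)/49$ on $[R/2,R]$, and so
\[
-\e\le\zeta(R)\le2+C\e R-\e R(e^{R/2}-1)/98.
\]
Since $\e$ is fixed, $R$ is bounded by an absolute constant, and so is $m$.

\emph{Step 3: the interior for $p=2$.} We use d'Alembert's formula with $r$ as the evolution variable. For $0\le r\le R$,
\[
v(t,r)=h(t,r)+\frac12\iint_{\triangle(t,r)}[\mu^2v-F(v)],
\]
where $\triangle(t,r):=\{(t',s):r<s<R,\ |t'-t|<s-r\}$ and $h$ is determined by the Cauchy data at $r=R$. By \eqref{ext} and \eqref{extgrad}, $|h|\le C$.

Let $A:=\max_{[0,R]}M$. The term $\mu^2v$ contributes at most $\mu^2R^2A/2$. Since $v(t,0)=0$, we get $\frac12\iint_{\triangle(t,0)}F(v)\le C+\mu^2R^2A/2$. As $F\ge0$ and $\triangle(t,r)\subset\triangle(t,0)$, the same bound holds for every $r\le R$. Therefore $A\le2C+\mu^2R^2A$, and $A\le4C$ for small $\mu$.

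Now $M(r)\lec e^{r/8}$ for all $r$. On $(0,1]$, \eqref{grad} gives first $|v_r|\lec1+|\log r|$, hence $M(r)\lec\sqrt r$, and then $|v_r|\lec1$. This proves the lemma for $p=2$.

\emph{Step 4: the bound on $R$ for $p=3$.} By \eqref{ext}, Lemma \ref{lem:slow} applies with $\Omega=2m$ and gives $|\dot v(t,R)|\lec\mu m$. So $|v(t,R)|\ge m/4$ for $|t-t_0|\le c/\mu$, and $\|v_r\|_2^2\ge m^2/(16R)$ at these times.

Integrate \eqref{vir} against $\varphi=\sech(\mu(t-t_0))$. Since $\ddot\varphi\le\mu^2\varphi$, we obtain
\[
\int\varphi\|\vec v\|^2dt\le8E_0\int\varphi\,dt.
\]
Hence $\e^2e^{2R}/R=m^2/R\lec E_0$. This bounds $R$ and $m$ in terms of $E_0$.

\emph{Step 5: the interior for $p=3$.} Let $0\le\chi(r)\le1$ be a smooth cutoff equal to $1$ on $[0,R]$ and to $0$ beyond $R+1$. Let $\varphi$ be the multiple of $\sech((t-t_1)/(R+1))$ with integral one, where $t_1$ is arbitrary. Multiplying \eqref{eq} by $\varphi\chi v$ gives
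\[
\iint\varphi\chi\,vF(v)=\iint\varphi\chi\,(v_r^2+\mu^2v^2-\dot v^2)+\frac12\iint(\ddot\varphi\chi-\varphi\chi'')v^2.
\]
The term with $\ddot\varphi$ is at most $\frac14\int\varphi\|v_r\|_2^2dt$. The term with $\chi''$ and the integral $\int_R^\I vF(v)\,dr$ are bounded by \eqref{ext}. Since $\int vF(v)\,dr=2\|\vec v\|^2-4E$, it follows that
\[
\frac34\int\varphi\|\vec v\|^2dt\le C(E_0).
\]
We conclude by \eqref{avg} and \eqref{HtoX}.
\end{proof}

\subsection{Proof of Theorem \ref{thm:rig}}
Take $K$ from Lemma \ref{lem:bound}, and let $\Omega$ be the diameter in $X$ of the curve $\{v(t)\}_{t\in\R}$. Lemma \ref{lem:slow} with $R=0$ gives $|e|\le C(K)\mu\Omega e^{r/8}$. Integrating \eqref{defect} from $r=0$, we get
\[
\|\Phi(v(t),\mu)\|_X\le C(K)\mu\Omega\qquad(t\in\R).
\]
By Lemma \ref{lem:dist}, the curve is covered by $n$ balls of radius $C(K)\mu^{1-\theta}\Omega$. Since it is connected,
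\[
\Omega\le2nC(K)\mu^{1-\theta}\Omega.
\]
Thus $\Omega=0$ for small $\mu$. The remaining assertions follow from Lemmas \ref{lem:bound} and \ref{lem:gap}. \qed

\section{Blow-up or boundedness}\label{s:blow}

From now on $\mu$ is fixed as in Theorem \ref{thm:rig}. The next argument is that of Cazenave \cite{C}.

\begin{prop}\label{prop:bdd}
A solution defined for all $t\ge0$ satisfies $\sup_{t\ge0}\|\vec v(t)\|\le C(\mu,A)$ whenever $\|\vec v(0)\|\le A$. The set of data which blow up is open.
\end{prop}

\begin{proof}
Suppose that $\mu^2y>8|E|$ and $\dot y>0$ at some time. By \eqref{vir} both inequalities persist, and $\ddot y\ge5\|\dot v\|_2^2\ge5\dot y^2/(4y)$. Then $y^{-1/4}$ is positive, concave and strictly decreasing on a half-line, which is absurd. Hence $y\le\max(y(0),8|E|/\mu^2)$.

Now $\ddot y\ge\|\vec v\|^2-8|E|$. Insert this in
\begin{gather*}
\int_{-1}^1(1-|s|)\ddot y(t+s)\,ds=y(t+1)-2y(t)+y(t-1)\qquad(t\ge1),\\
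\int_0^2(2-s)\ddot y(s)\,ds=y(2)-y(0)-2\dot y(0).
\end{gather*}
We obtain a bound for $\int\|\vec v\|^2dt$ on unit intervals covering $[0,\I)$, and \eqref{avg} proves the first claim.

If the data of global solutions converge, the limit solution inherits this bound on its maximal interval, and so is global. This proves the second claim.
\end{proof}

\section{Scattering of global solutions}\label{s:scat}

Let $\Sigma$ be the finite set of stationary states in Theorem \ref{thm:rig}. On bounded subsets of $H^1_0$, locally uniform convergence is given by the norm $\sup_rr^{-1/4}e^{-r/4}|\cdot|$. Distances in this section refer to that norm.

\begin{prop}\label{prop:scat}
Every solution with data in $\UU$ which is defined for all $t\ge0$ scatters to some $\phi\in\Sigma$. Moreover
\begin{equation}\label{split}
E(\vec v)=J(\phi)+\tfrac12\|\vec v^+\|^2.
\end{equation}
\end{prop}

\begin{proof}
The solution is bounded by Proposition \ref{prop:bdd}. Apply Lemma \ref{lem:limit} with $v_n=v$. Every limit of $v(t_n+\cdot)$ with $t_n\to\I$ is nonradiative, and has energy at most $E(\vec v)$. By Theorem \ref{thm:rig} it belongs to $\Sigma$. Hence $\dist(v(t),\Sigma)\to0$.

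As $\Sigma$ is finite and $v(t)$ is continuous, $v(t)$ tends to a single $\phi\in\Sigma$. By Proposition \ref{prop:mfd} it scatters to $\phi$. The free wave is $v^+$, since $S(-t)\vec\phi\rightharpoonup0$. Letting $t\to\I$ in the energy gives \eqref{split}.
\end{proof}

The next statement plays the role of the one-pass theorem of \cite{NS}. It says that solutions close to one which scatters to $\phi$ cannot make a late excursion and still scatter to $\phi$.

\begin{prop}\label{prop:pass}
Let $\vec v_n(0)\in\M_\phi$ converge to $\vec v(0)\in\UU$. Then $v$ scatters to some $\psi\in\Sigma$ with $J(\psi)\ge J(\phi)$. If $J(\psi)=J(\phi)$, then $\psi=\phi$ and
\[
\lim_{T\to\I}\sup_n\,[v_n(T+\cdot)-\phi]=0.
\]
\end{prop}

\begin{proof}
By Proposition \ref{prop:bdd} the $v_n$ are uniformly bounded and $v$ is global. So $v$ scatters to some $\psi$. By Lemma \ref{lem:limit}, $\vec v_n^+(0)\rightharpoonup\vec v^+(0)$. By \eqref{split},
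\[
J(\psi)-J(\phi)=\tfrac12\lim_n\big(\|\vec v_n^+\|^2-\|\vec v^+\|^2\big)\ge0.
\]

If equality holds, then $\vec v_n^+(0)$ converges strongly. Lemma \ref{lem:limit} and Theorem \ref{thm:rig}, applied to subsequences and to each single $v_n$, show that $\sup_n\dist(v_n(t),\Sigma)\to0$ as $t\to\I$. So after a time independent of $n$, each $v_n(t)$ stays near one point of $\Sigma$. That point is its limit $\phi$. This proves the uniform convergence, and letting $n\to\I$ gives $\psi=\phi$.
\end{proof}

\section{Classification of the global behavior, proofs of the theorems}\label{s:class}

Theorem \ref{thm:cubic} follows from Theorem \ref{thm:rig} and Proposition \ref{prop:scat}.

\begin{proof}[Proof of Theorem \ref{thm:mfd}]
The statement on $\overline{\M_\phi}$ is contained in Proposition \ref{prop:pass}, and $\B$ is open by Proposition \ref{prop:bdd}.

Let $\vec v_*(0)\in\M_\phi$. By Proposition \ref{prop:bdd} we can fix $A$ as in Proposition \ref{prop:mfd} so that $\|\vec v-\vec\phi\|\le A$ for all global solutions with data near $\vec v_*(0)$. Let $\e_1$ be the corresponding constant.

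We claim that for $T$ large, $[v(T+\cdot)-\phi]\le\e_1$ for all data in $\M_\phi$ close enough to $\vec v_*(0)$. Otherwise there are $\vec v_n(0)\to\vec v_*(0)$ in $\M_\phi$ with $[v_n(n+\cdot)-\phi]>\e_1$, which contradicts Proposition \ref{prop:pass}.

Near $\vec v_*(0)$, the set $\M_\phi$ is therefore the preimage of $\mathcal W$ under the time $T$ flow, which is a local analytic diffeomorphism. So $\M_\phi$ is an embedded submanifold of codimension $d(\phi)$. In particular $\M_0$ is open, and the finitely many other $\M_\phi$ are nowhere dense.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:quad}]
Here $\Sigma=\{0,Q\}$, so Proposition \ref{prop:scat} gives the trichotomy. The set $\M_Q$ is the complement of the open set $\B\cup\M_0$, hence closed. It is a hypersurface by Theorem \ref{thm:mfd} and \eqref{sharp}. It is connected by Proposition \ref{prop:mfd}(3).

Near a point of $\M_Q$, each of the two sides is connected, so it lies entirely in $\B$ or entirely in $\M_0$. The number of sides lying in $\B$ is locally constant on $\M_Q$, hence constant. We compute it at $\vec Q$ by the argument of \cite{PS}.

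For $\alpha\ne1$ near $1$, the data $\alpha\vec Q$ have energy $(3\alpha^2-2\alpha^3)J(Q)<J(Q)$. By \eqref{split} they are not in $\M_Q$. By \eqref{sharp}, $\|(v(t),0)\|$ never equals $\|\vec Q\|$. If $\alpha<1$ the solution is therefore bounded, so it scatters to $0$. If $\alpha>1$, scattering to $0$ would give $E=\frac12\lim\|\vec v\|^2\ge3J(Q)$, so the solution blows up. Thus exactly one side lies in $\B$.

Time reversal gives the same picture for $t<0$. At $\vec Q$ the two hypersurfaces have the tangent spaces
\[
\{(z_0,z_1):\langle k_1z_0\pm z_1,\rho_1\rangle=0\},
\]
which are transversal. So there are local coordinates in which they are $\{x_1=0\}$ and $\{x_2=0\}$. The forward behavior is determined by whether $x_1$ is positive, negative or zero, and the backward behavior likewise by $x_2$. Hence all nine combinations occur.
\end{proof}

\appendix
\section{Table of Notation}
{\small
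\begin{center}
\begin{tabular}{l|l|l}
\hline
symbols & description & defined in\\
\hline
$v$, $F$, $\|\vec v\|$ & reduced unknown, nonlinearity, energy norm & \eqref{eq}\\
$X$, $G_\ka$, $\Phi$ & setting of the stationary equation & \eqref{G}, \eqref{Phi}\\
$V$, $L$, $d(\phi)$ & linearization and Morse index & Section \ref{s:stat}\\
$Y$, $Y'$, $Z$, $\|\cdot\|_*$ & space-time norms & Section \ref{s:mfd}\\
$[w]$ & local size of $w$ for $t\ge0$ & \eqref{loc}\\
$B_\pm$, $U_x^\pm$ & one-way operators & \eqref{BU}\\
$v^+$ & outgoing free wave & Lemma \ref{lem:limit}\\
$\UU$, $\B$, $\M_\phi$ & sets of initial data & Section 1\\
\hline
\end{tabular}
\end{center}}

\end{document}
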